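\documentclass[12pt, letterpaper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\title{Eigenfunctions on hyperbolic cone surfaces have full support}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Bad}{Bad}
\DeclareMathOperator{\Gap}{Gap}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
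\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We show that on a compact hyperbolic surface with conic singularities of arbitrary angles, every Laplace eigenfunction has a definite fraction of its mass in each nonempty open set, and every semiclassical measure has full support. The mass bound also holds on all compact hyperbolic polygons. As a consequence, the Schr\"odinger equation on these spaces is observable from any open set in any time.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Quantum ergodicity describes almost all eigenfunctions of a chaotic system. In this paper we prove a result about \emph{every} eigenfunction on a class of singular spaces. Let $\overline M$ be a compact connected oriented surface and $\cP\subset\overline M$ a finite set. Suppose that $M=\overline M\setminus\cP$ carries a hyperbolic metric which near each $p\in\cP$ has the form
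\[
dr^2+\sinh^2r\,d\theta^2,\qquad \theta\in\R/\Theta_p\mathbb Z .
\]
We call $M$ a \emph{hyperbolic cone surface}. The cone angles $\Theta_p>0$ are arbitrary. We write $\Delta$ for the Friedrichs extension of the positive Laplacian.

\begin{theorem}[Lower bound on the mass of eigenfunctions]\label{thm:mass}
Let $M$ be a hyperbolic cone surface, or a compact polygon in the hyperbolic plane with Dirichlet or Neumann boundary conditions. For every nonempty open set $\Omega\subset M$ there is $c>0$ such that
\[
\int_\Omega|\phi|^2\ge c\int_M|\phi|^2
\]
for all eigenfunctions $\phi$ of $\Delta$.
\end{theorem}

When the geodesic flow is ergodic, a density one subsequence of eigenfunctions equidistributes. This is due to \v Snirel'man, Zelditch and Colin de Verdi\`ere \cite{Sn,Ze,CdV} on closed manifolds, and to G\'erard--Leichtnam and Zelditch--Zworski \cite{GL,ZZ} for billiards. Baskin--Gell-Redman--Han \cite{BGH} proved it for a class of singular spaces whose examples are the Riemann moduli spaces and hyperbolic cone surfaces. These theorems say nothing about the remaining eigenfunctions, which can fail to equidistribute \cite{Ha}. In negative curvature there should be no exceptions \cite{RS}; see \cite{No} for a survey of progress on this conjecture.

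For smooth hyperbolic surfaces, Theorem~\ref{thm:mass} is due to Dyatlov--Jin \cite{DJ}, who used the fractal uncertainty principle of Bourgain--Dyatlov \cite{BD}. Their result was extended to variable curvature in \cite{DJN} and to noncompact covers in \cite{FGW}. By passing to a finite cover, it also applies when all cone angles have the form $2\pi/n$. To our knowledge no such bound was known for any other cone angles. On Euclidean polygons and cone surfaces, Hassell--Hillairet--Marzuola \cite{HHM} proved the bound when $\Omega$ is a neighborhood of the singular points.

At a general cone point the geodesic flow is discontinuous and waves are diffracted \cite{CT,MW}. The proof in \cite{DJ} uses Egorov's theorem for times of order $\log\lambda$, where $\lambda$ is the frequency, and this is not available here. The proof in \cite{BGH} discards the geodesics that pass near $\cP$, because they have small Liouville measure. For a single eigenfunction this is not allowed, since those geodesics might carry all of its mass.

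We deduce Theorem~\ref{thm:mass} from the following estimate in phase space.

\begin{theorem}\label{thm:main}
Let $M$ be a hyperbolic cone surface. Let $A\in\Psi^0(M)$ be a classical pseudodifferential operator with Schwartz kernel compactly supported in $M\times M$ and $\sigma_0(A)\not\equiv0$. Then there are $C,\lambda_0$ such that, for all $\lambda\ge\lambda_0$ and all $u$ in the domain of $\Delta$,
\[
\|u\|_{L^2}\le C\|Au\|_{L^2}+C\,\frac{\log\lambda}{\lambda}\,\|(\Delta-\lambda^2)u\|_{L^2}.
\]
\end{theorem}

A measure $\mu$ on $S^*M$ is a \emph{semiclassical measure} if there are normalized eigenfunctions $\phi_j$, with eigenvalues tending to infinity, such that $\la A\phi_j,\phi_j\ra\to\int\sigma_0(A)\,d\mu$ for all compactly supported $A\in\Psi^0(M)$. Since $\|A\phi_j\|^2\to\int|\sigma_0(A)|^2d\mu$, we obtain:

\begin{cor}\label{cor:support}
For every nonempty open $U\subset S^*M$ there is $c_U>0$ such that $\mu(U)\ge c_U$ for all semiclassical measures $\mu$. In particular $\supp\mu=S^*M$.
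\end{cor}

In Section~\ref{sec:polygons} we also deduce observability of the Schr\"odinger equation from any open set, which for smooth hyperbolic surfaces is due to Jin \cite{Jin}.

The proof uses two properties of the geodesic flow $\Phi_t$. We identify vectors with covectors. An \emph{unstable arc} is an arc of a horocycle immersed in $M$, together with its outward unit normals. The geodesics issuing from it form a \emph{beam}. The arc, or the beam, is \emph{free} up to time $t$ if none of these geodesics meets $\cP$ by that time. Its image under $\Phi_t$ is then an unstable arc which is $e^t$ times longer.
\begin{enumerate}
\item[(D1).] For every nonempty open $U\subset S^*M$ and $\delta>0$ there are $\nu,T>0$ with the following property. Every unstable arc of length $\delta$ has a subarc of length $\nu\delta$ which is free up to some time $t\le T$, and whose image at that time lies in $U$ and has length at most $1/2$.
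\item[(D2).] There is $\nu_0>0$ such that for every $m$, each unstable arc of sufficiently small length $d\le d(m)$ has a subarc of length $\nu_0d$ which is free up to time $m$.
\end{enumerate}
We verify both in Section~\ref{sec:flow}. It is essential that $\nu_0$ does not depend on $m$.

Suppose that $Au$ is small. We magnify $u$ by the factor $\lambda^{1/2}$ around a typical point of phase space and obtain a function $v$ on the line. The variable of $v$ labels the futures of nearby geodesics, and the variable of its Fourier transform labels their pasts. An interval in either variable thus determines a thin beam. If the beam becomes macroscopic before meeting $\cP$, then by (D1) part of it enters the region where $u$ is small. This is the mechanism that produces porosity in \cite{DJ}. If the beam is cut while very thin, then by (D2) part of it survives for a long time afterwards. The surviving parts sweep out almost disjoint regions of phase space, so they too carry little mass. Hence $v$ and its Fourier transform have gaps at most scales, which contradicts a theorem of Beurling.

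The magnification fails only if the mass of $u$ lies within $O(\lambda^{-1/2})$ of geodesics joining two cone points. We exclude this by a positive commutator argument. At no stage do we need to describe the diffracted wave.

\begin{rmk}
Taking a single cone point of angle $2\pi$ gives a new proof of the theorem of \cite{DJ}, which does not use \cite{BD}. We use constant curvature throughout, and we do not treat the Weil--Petersson metric.
\end{rmk}

\section{Preliminaries}\label{sec:prelim}

\subsection{Wave packets}
Write points of the upper half-plane $\HH$ as $z=x+ie^{-t}$. The lines $x=\mathrm{const}$ form a beam, and $t$ is a Busemann function. We also use Fermi coordinates $(s,r)$ about the axis $x=0$:
\[
z=e^{-s}(\tanh r+i\sech r),\qquad t=s+\log\cosh r .
\]
For $\rho\in S^*M$, let $D_\rho$ be the germ at $i$ of the orientation preserving isometry from $\HH$ to $M$ that takes $\partial_t$ to $\rho$. A simply connected open set $V\ni i$ is \emph{admissible} for $\rho$ if $D_\rho$ extends to a local isometry $V\to M$. We then write $f_\rho=f\circ D_\rho$ for functions $f$ on $M$. For a fixed unit vector $\omega$ over $V$, the map $\rho\mapsto dD_\rho(\omega)$ is injective and preserves the Liouville measure $d\rho$, since locally it is a right translation in $\mathrm{PSL}_2(\R)$.

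Let $0<\alpha\le1$. An \emph{$(\alpha,K)$-packet} is a function $k=e^{i\lambda\beta}a$ on $\HH$, where $\beta$ is a Busemann function, $a\in C_c^\infty(\HH)$ has support of diameter at most $K$ and area at most $K\alpha$, and $|\nabla^ja|\le K\alpha^{-1/2-j}$ for $j\le3$. Suppose $\supp k\subset V$, with $V$ admissible for all $\rho$ in a set $\cE$. We associate to $k$ the operator
\[
T:L^2(M)\to L^2(\cE),\qquad Tf(\rho)=\lambda^{1/2}\la f_\rho,k\ra .
\]

\begin{lemma}[Bessel inequality]\label{lem:bessel}
We have $\|T\|\le C_K$. More generally, let $T'$ be associated to an $(\alpha',K)$-packet $k'$ and a set $\cE'$, where $\alpha'\ge\alpha$. Suppose that the images of $\nabla\beta(z)$ and $\nabla\beta'(z')$ make an angle at least $\theta_0$ whenever $D_\rho z=D_{\rho'}z'$ with $\rho\in\cE$, $\rho'\in\cE'$, $z\in\supp k$, $z'\in\supp k'$. Then
\[
\|TT'^*\|\le C_K(\alpha'/\alpha)^{1/2}(1+\lambda\alpha\theta_0)^{-2}.
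\]
\end{lemma}

\begin{proof}
The kernel of $TT'^*$ at $(\rho,\rho')$ is $\lambda$ times the integral of $\overline{k(z)}k'(z')$ over the surface $\{(z,z'):D_\rho z=D_{\rho'}z'\}$. On each component of this surface the integrand has compact support, and $z'=gz$ for a fixed isometry $g$. Let $\theta$ be the angle between the gradients of $\beta$ and $\beta'\circ g$. On the support of the integrand $\theta$ varies by a bounded factor, $|\nabla(\beta-\beta'\circ g)|$ is comparable to $\theta$, and the higher derivatives are $O(\theta)$. Three integrations by parts bound the kernel by
\[
C\lambda(\alpha\alpha')^{-1/2}\int(1+\lambda\alpha\theta)^{-3},
\]
where the integral is over the pairs $(z,z')$ in the supports with $D_\rho z=D_{\rho'}z'$.

Integrate this in $\rho'$. For fixed $z'$, use $dD_{\rho'}(\nabla\beta'(z'))\in S^*M$ as the variable of integration. The result is at most
\[
C\lambda(\alpha\alpha')^{-1/2}\,|\supp k|\,|\supp k'|\int_{\theta_0}^{\infty}(1+\lambda\alpha\theta)^{-3}d\theta\le C(\alpha'/\alpha)^{1/2}(1+\lambda\alpha\theta_0)^{-2}.
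\]
The same bound holds for the integral in $\rho$, and Schur's test applies. The first claim is the case $T'=T$, $\theta_0=0$.
\end{proof}

Set $E=\lambda^2+\frac14$. For $a\in C_c^\infty(\R^2_{s,Y})$ and $u\in L^2(M)$ put
\[
k_a=\lambda^{1/4}e^{i\lambda s}a(s,\lambda^{1/2}r),\qquad C_\rho(a)=\lambda^{1/2}\la u_\rho,k_a\ra .
\]
Then $k_a$ is a $(\lambda^{-1/2},K)$-packet with $\beta=t$. Since $\Delta=-\partial_r^2-\tanh r\,\partial_r-\sech^2r\,\partial_s^2$, we have
\begin{equation}\label{eq:parax}
(\Delta-E)k_a=-2\lambda k_{a'},\qquad a'=(i\partial_s-H)a+O(\lambda^{-1}),\qquad H=\tfrac12(D_Y^2-Y^2).
\end{equation}
Here $D_Y=-i\partial_Y$, and remainders in amplitudes are measured in $C_c^\infty$. The operator $H$ is essentially self-adjoint on $C_c^\infty(\R)$. Thus every distributional solution of $i\partial_sU=HU$ which is square integrable on a strip has the form $e^{-isH}f$, as one sees by mollifying in $s$.

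If $Y_0''=Y_0$, then $Y_0(s)\partial_r-Y_0'(s)\tanh r\,\partial_s$ is a Killing field. Let $g$ be its flow at time $\lambda^{-1/2}$. Taylor expansion gives
\begin{equation}\label{eq:axis}
k_a\circ g^{-1}=k_{\tilde a},\qquad \tilde a=e^{i(Y_0'(s)Y+c(s))}a(s,Y-Y_0(s))+O(\lambda^{-1/2}),
\end{equation}
with $c(s)$ real, locally uniformly in $Y_0$.

\subsection{Mass away from the cone points}
Fix $r_1>0$ so that the balls of radius $r_1$ about the cone points are disjoint exact cones. Let $\cV_\lambda$ be the span of the eigenfunctions with eigenvalue $\frac14+\mu^2$, $|\mu-\lambda|\le1$. Let $\pi:S^*M\to M$ be the projection.

\begin{lemma}\label{lem:frame}
There are $r_0,c>0$ and a real even amplitude $a_0$, supported in $|s|\le r_0/10$, such that
\[
\int_{\cK}|C_\rho(a_0)|^2d\rho\ge c\|u\|^2,\qquad \cK=\{\rho:d(\pi\rho,\cP)\ge r_0/2\},
\]
for all large $\lambda$ and all $u\in\cV_\lambda$.
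\end{lemma}

\begin{proof}
Let $f=(\Delta-E)u$, so that $\|f\|+\|\nabla u\|\le C\lambda\|u\|$. Near a cone point put $S=\sinh r$ and
\[
e(r)=\int\big(S^2|u_r|^2-|u_\theta|^2+ES^2|u|^2\big)d\theta,\qquad w(r)=\int\big(|\nabla u|^2+E|u|^2\big)S\,d\theta .
\]
Then $|e|\le Sw$ and $\int_0^{r_1}w\le C\lambda^2\|u\|^2$. In particular $\liminf_{r\to0}|e(r)|=0$. Integrating the Rellich identity
\[
e'=2ESS'\int|u|^2d\theta-2\operatorname{Re}\int S^2f\bar u_r\,d\theta
\]
shows that the mass $m(r)$ of $u$ in the ball of radius $r$ satisfies $2Em(r)\le S(r)(w(r)+2\|f\|\|\nabla u\|)$. Divide by $S$ and integrate from $r_0$ to $r_1$. This gives $m(r_0)\log(r_1/r_0)\le C\|u\|^2$. So we may fix $r_0<1$ such that every element of $\cV_\lambda$ has at least half of its mass in $M'=\{d(\cdot,\cP)\ge r_0\}$.

Take $a_0\ge0$ even, nonzero and supported in $|s|,|Y|\le r_0/10$. Let $T$ be the operator associated to $k_{a_0}$ and $\cK$. At points of $M'$, the operator $T^*T$ is integration against a point-pair invariant over a developed disc. There it multiplies an eigenfunction with eigenvalue $\frac14+\mu^2$ by the Selberg transform
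\[
c(\mu)=c_0\lambda\int_{\partial\HH}\big|\la P_b^{1/2-i\mu},k_{a_0}\ra\big|^2db .
\]
Here $P_b$ and $db$ are the Poisson kernel and visual measure based at $i$, and $c_0>0$ is a constant. Suppose $|\mu-\lambda|\le1$ and $b$ is within a small multiple of $\lambda^{-1/2}$ of $\infty$. Then the phase of $P_b^{1/2-i\mu}\overline{k_{a_0}}$ varies by less than $1$ on its support, so the inner product has size $\lambda^{-1/4}$. Hence $c(\mu)\ge c$.

It follows that on $M'$ the function $T^*Tu$ agrees with an element of $\cV_\lambda$ of norm at least $c\|u\|$. So $\|T^*Tu\|\ge c\|u\|/2$, and the lemma follows from $\|T^*\|\le C$.
\end{proof}

\subsection{Two estimates on the line}
Let $Z=\frac12(YD_Y+D_YY)$ be the generator of dilations. The bounded operator $G=\tanh Z$ commutes with the indicator functions $\one_\pm$ of the half-lines $\pm Y>0$. The next lemma is a variant of the positive commutators of Kato \cite{Ka} and Soffer \cite{So}.

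\begin{lemma}\label{lem:mono}
If $0\ne f\in L^2(\R)$ and $f_s=e^{-isH}f$, then $\la Gf_s,f_s\ra$ is strictly increasing in $s$.
\end{lemma}

\begin{proof}
The function $\tanh$ is bounded and holomorphic on the strip $|\operatorname{Im}q|\le1$. Shifting the contour in the Mellin transform gives $\tanh(Z)Y=Y\tanh(Z-i)$ and $\tanh(Z)D_Y=D_Y\tanh(Z+i)$ on Schwartz functions. For Schwartz $f$ we therefore have
\[
\frac d{ds}\la Gf_s,f_s\ra=\|h(Z)^{1/2}D_Yf_s\|^2+\|h(Z)^{1/2}Yf_s\|^2,
\]
where
\[
h(q)=\operatorname{Im}\tanh(q+i)=\frac{\sin2}{\cosh2q+\cos2}>0 .
\]
Monotonicity for all $f$ follows by density.

Suppose $\la Gf_s,f_s\ra$ is constant on an interval, and take Schwartz functions $f^n\to f$. Then $h(Z)^{1/2}Yf^n_s\to0$ in $L^2(ds\,dY)$ over that interval. The functions
\[
g=\one_\pm|Y|^{-1/2}e^{-(\log|Y|-c)^2},\qquad c\in\R,
\]
lie in the domain of $h(Z)^{-1/2}$, and $Yg\in L^2$. Hence $\la f_s,Yg\ra=0$ on the interval. In the variable $\log|Y|$ the functions $Yg$ are multiples of the translates of a Gaussian, so their span is dense. Thus $f=0$.
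\end{proof}

We normalize the Fourier transform by $\cF v(\xi)=\pi^{-1/2}\int e^{-2iX\xi}v(X)\,dX$, and write $v^+=v$, $v^-=\cF v$. We use the following form of Beurling's gap theorem \cite[\S VII.A.2]{Ko}.

\smallskip
\emph{Let a finite complex measure on $\R$ vanish on disjoint intervals $(a_n,b_n)\subset(0,\infty)$, arranged in increasing order, with $\sum((b_n-a_n)/a_n)^2=\infty$. If its Fourier transform vanishes on an interval, then the measure is zero.}
\smallskip

The theorem extends to tempered distributions when the lengths $b_n-a_n$ tend to infinity. Indeed, convolve with a smooth bump of small support, and then multiply by the Fourier transform of another such bump. This produces a Schwartz function and only slightly shrinks the gaps on both sides.

\begin{lemma}[Uncertainty principle]\label{lem:up}
For every $\nu>0$ there is $\Gamma=\Gamma(\nu)$ such that the following holds for all integers $N\ge\Gamma$. For each sign $\pm$, divide the dyadic intervals into good and bad ones. In each good interval $I$ choose a subinterval $I'$, its gap, with $|I'|\ge\nu|I|$. Put
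\begin{align*}
\Bad(v)&=\frac1{2N+1}\sum_{|j|\le N}\sum_\pm\sum_{\substack{|I|=2^j\\ \mathrm{bad}}}\int_I|v^\pm|^2,\\
\Gap(v)&=\frac1{2N+1}\sum_{|j|\le N}\sum_\pm\sum_{\substack{|I|=2^j\\ \mathrm{good}}}\int_{I'}|v^\pm|^2 .
\end{align*}
Then $\|v\|^2\le10\Bad(v)+\Gamma\Gap(v)$ for all $v\in L^2(\R)$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of such data with $N\to\infty$, $\|v\|=1$, $\Bad(v)<1/10$ and $\Gap(v)\to0$. Choose $j$ uniformly at random in $[-N,N]$. Dilate $v$ so that the scale $2^j$ of $v^+$, and hence the scale $2^{-j}$ of $v^-$, becomes $1$. We use the dilated coordinates from now on.

Let $\varphi_k$ be the Hermite basis, with $\varphi_0$ proportional to $e^{-X^2}$, and let $W_{x,\xi}\varphi=e^{2i\xi X}\varphi(X-x)$. Choose $(x,\xi)$ at random with density $\pi^{-1}|\gamma|^2$, where $\gamma=\la v,W_{x,\xi}\varphi_0\ra$. The marginals of $x$ and $\xi$ are $|v^+|^2*|\varphi_0|^2$ and $|v^-|^2*|\varphi_0|^2$. So, with probability at least $0.99$, they are within distance $10$ of random points $x_0,\xi_0$ having densities $|v^+|^2$ and $|v^-|^2$.

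Let $\|f\|_*^2=\sum_k(1+k)^{-2}|\la f,\varphi_k\ra|^2$. By Plancherel's theorem, for each $j$ and each $w\in L^2$,
\begin{equation}\label{eq:transport}
\mathbb E_{x,\xi}\,\|\gamma^{-1}W_{x,\xi}^*w\|_*^2\le2\|w\|^2 .
\end{equation}
Put $f=\gamma^{-1}W_{x,\xi}^*v$, so that $\la f,\varphi_0\ra=1$. Consider the following events.
\begin{enumerate}
\item $\|f\|_*^2\le20$.
\item The dyadic interval of length $1$ containing $x_0$ is good.
\item For every $n\ge0$, at most half of the dyadic intervals of lengths $1,2,\dots,2^n$ containing $\xi_0$ are bad. (Scales outside the original range are not counted as bad.)
\end{enumerate}
The first fails with probability at most $1/10$, by \eqref{eq:transport}. The second fails with probability at most $\Bad(v)$. The third fails with probability at most $2\Bad(v)$, by the one-sided maximal inequality in the variable $j$.

Fix $i\ge0$ and a sign. Define $w$ by letting $w^\pm$ be the restriction of $v^\pm$ to the gaps of the good intervals of length $2^i$. With probability tending to one this scale lies in the original range. Since $\Gap(v)\to0$, \eqref{eq:transport} shows that $\|\gamma^{-1}W^*_{x,\xi}w\|_*\to0$ in probability.

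We may thus choose $(j,x,\xi,x_0,\xi_0)$ along the sequence so that all of the above holds, for all $i$. A subsequence of the functions $f$ converges to a tempered distribution $f_\infty$ with $\la f_\infty,\varphi_0\ra=1$. By (2), $f_\infty$ vanishes on an interval. By (3), for infinitely many $i$, $\cF f_\infty$ vanishes on an interval of length $\nu2^i$ within distance $2^i+10$ of the origin. After shrinking these intervals and passing to a subsequence, they satisfy the hypothesis of Beurling's theorem on one of the two half-lines. So $f_\infty=0$, a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Suppose Theorem~\ref{thm:main} is false. Then there is a sequence $\lambda\to\infty$, and functions $u=u_\lambda$, with
\begin{equation}\label{eq:standing}
\|u\|=1,\qquad \|Au\|\to0,\qquad\|(\Delta-E)u\|=o(\lambda/\log\lambda).
\end{equation}
Projecting to $\cV_\lambda$ changes $u$ by $o(1)$, so we may assume that $u\in\cV_\lambda$. We pass to subsequences without comment. Let $U\subset S^*M$ be a nonempty open set on which $A$ is elliptic. Note that $\bar u$ also satisfies \eqref{eq:standing}, for an operator which is elliptic on $-U$.

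\subsection{Orbits that avoid the cone points}
A \emph{saddle connection} is an oriented geodesic of $M$ which begins and ends at points of $\cP$. Saddle connections have length at least $r_1$, and there are finitely many of bounded length (see Section~\ref{sec:flow}). Define
\[
\cG^\pm(R)=\{\rho\in\cK:\ d(\pi\Phi_{\pm t}\rho,\cP)\ge e^{3R}\lambda^{-1/2}\text{ for }0\le t\le R\}.
\]

\begin{prop}\label{prop:free}
After possibly replacing $u$ by $\bar u$, there are $c>0$ and $R=R(\lambda)\to\infty$ such that $e^{3R}\lambda^{-1/2}\to0$ and $\int_{\cG^+(R)}|C_\rho(a_0)|^2d\rho\ge c$.
\end{prop}

\begin{proof}
We first show that $u$ has no mass at scale $\lambda^{-1/2}$ along any saddle connection.

A geodesic $\gamma$ that ends at a cone point has two continuations $\gamma^\pm$, which make an angle $\pi$ with $\gamma$ on the side $\pm r>0$. Each map $\gamma\mapsto\gamma^\pm$ is a bijection from the incoming to the outgoing geodesics. Consider the countable family of maximal geodesics consisting of the saddle connections, their continuations, and their predecessors. In Fermi coordinates along each such $\gamma$, let $U_\gamma(s,Y)$ be a weak limit in $L^2_{\mathrm{loc}}$ of
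\[
\lambda^{-1/4}e^{-i\lambda s}u(s,\lambda^{-1/2}Y).
\]
Take finitely many of these geodesics, and packets $k_{a_\gamma}$ along them. The square of the norm of their sum on $M$ tends to $\sum\|a_\gamma\|^2$. Indeed, transversal crossings have area $O(\lambda^{-1})$, and the cross terms from opposite orientations oscillate. Hence
\[
\sum_\gamma\iint|U_\gamma|^2\,ds\,dY\le1 .
\]
By \eqref{eq:parax} and \eqref{eq:standing}, $i\partial_sU_\gamma=HU_\gamma$, so $\|U_\gamma(s)\|$ is independent of $s$. Therefore $U_\gamma=0$ if $\gamma$ is infinite, and the sum of $\|U_\sigma(s)\|^2$ over all saddle connections $\sigma$ is finite.

On the side $\pm r>0$, the Fermi coordinates of $\gamma$ continue smoothly to those of $\gamma^\pm$. So on the side $\pm Y>0$ the weak limit solves the same equation across the junction, and is weakly continuous in $s$ there. Thus $\one_\pm U_\gamma$ at the end of $\gamma$ equals $\one_\pm U_{\gamma^\pm}$ at the start of $\gamma^\pm$, up to a factor of modulus one. Since $G$ commutes with $\one_\pm$,
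\[
\sum_\sigma\la GU_\sigma,U_\sigma\ra\Big|_{\text{end}}=\sum_\sigma\la GU_\sigma,U_\sigma\ra\Big|_{\text{start}} .
\]
By Lemma~\ref{lem:mono}, every $U_\sigma$ is zero.

Now fix $R$, and let $\rho\in\cK$ lie in neither $\cG^+(R)$ nor $\cG^-(R)$. Follow its orbit in both directions until it first comes to distance $e^{3R}\lambda^{-1/2}$ from $\cP$. The neighborhood of this radius of the orbit segment develops to a strictly convex set, with two cone points on its boundary. They are joined by a saddle connection $\sigma$ of length at most $2R+1$, and $\rho$ is within $O(\lambda^{-1/2})$ of a tangent vector of $\sigma$.

The set of such $\rho$ therefore has measure $O(\lambda^{-1})$. By \eqref{eq:axis}, $|C_\rho(a_0)|$ is $\lambda^{1/2}$ times the modulus of the pairing of $u$ with a packet along $\sigma$, whose amplitude stays in a bounded subset of $C_c^\infty$. Since $U_\sigma=0$, we get $|C_\rho(a_0)|^2=o(\lambda)$ uniformly. So these $\rho$ contribute $o(1)$ to the integral in Lemma~\ref{lem:frame}.

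The sets $\cG^\pm(R)$ decrease with $R$. Hence, for one choice of sign, the integral over $\cG^\pm(R)$ has limit at least $c>0$ for every integer $R$. Replacing $u$ by $\bar u$ and $\rho$ by $-\rho$ exchanges the signs. Finally, let $R$ tend to infinity slowly.
\end{proof}

\subsection{The magnification}
With $R$ as in Proposition~\ref{prop:free}, put
\[
b(\rho)=\max\big(0,\,1-e^{-R}\lambda^{1/2}\dist(\rho,\cG^+(R))\big).
\]
Orbits starting within $2e^R\lambda^{-1/2}$ of $\cG^+(R)$ stay at distance at least $\frac12e^{3R}\lambda^{-1/2}$ from $\cP$ up to time $R$. So for any fixed amplitude $a$ supported in $\{s>-r_0/4\}$, the quantity $C_\rho(a)$ is defined for all such $\rho$ once $\lambda$ is large. For these amplitudes put
\[
\Pi a=\int e^{isH}a(s,\cdot)\,ds\in L^2(\R).
\]
The map $\Pi$ has dense range. The limit in the next lemma is in the spirit of two-microlocal measures \cite{FK}.

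\begin{lemma}\label{lem:schur}
There is $c_*>0$ such that, for all such $a$,
\[
\lim_{\lambda\to\infty}\int|C_\rho(a)|^2\,b\,d\rho=c_*\|\Pi a\|^2 .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:bessel} and a diagonal argument, the limit
\[
\cQ(a,a')=\lim\int C_\rho(a)\overline{C_\rho(a')}\,b\,d\rho
\]
exists and is a continuous nonnegative Hermitian form. By \eqref{eq:parax}, \eqref{eq:standing} and Lemma~\ref{lem:bessel}, it vanishes if either argument is in the range of $i\partial_s-H$. Its distribution kernel therefore solves a Schr\"odinger equation in each pair of variables. In particular the kernel is smooth in $(s,s')$ with values in distributions of $(Y,Y')$. This defines forms $\cQ_{s,s'}$ on $C_c^\infty(\R)$.

Translation of $\rho$ by the element $g$ of \eqref{eq:axis} preserves $d\rho$ and changes $b$ by $O(e^{-R})=o(1)$. Hence $\cQ_{s,s}$ is invariant under translations and modulations in $Y$. Invariance under modulations shows that its kernel is annihilated by $Y-Y'$. Invariance under translations then shows that $\cQ_{s,s}$ is a multiple $c(s)$ of the $L^2$ inner product.

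By the Cauchy--Schwarz inequality, $\cQ_{s,s'}$ is bounded on $L^2$, locally uniformly in $(s,s')$. Uniqueness for the Schr\"odinger equation now shows that $c(s)$ is a constant $c_*$ and that $\cQ(a,a)=c_*\|\Pi a\|^2$. Taking $a=a_0$ and using Proposition~\ref{prop:free} gives $c_*>0$.
\end{proof}

\subsection{Gaps}
Fix a nonempty open $U'\Subset U$. Choose $\kappa\le1/2$, the reciprocal of an integer, so that orbits starting in $U'$ stay in a compact subset of $U$ for $|t|\le2\kappa$. Fix a real function $\chi\in C_c^\infty(-\kappa,\kappa)$ with $\int\chi=1$.

Let $1\le B\le L$ be parameters independent of $\lambda$, and use the coordinate $X=\lambda^{1/2}x/L$ on $\HH$. Let $\cE_0$ be the set of $\rho$ for which $\{|X|<2B,\ -2<t<3\}$ is admissible. For $\rho\in\cE_0$, a closed interval $I\subset[-B,B]$ determines a beam in $M$. Its width at time $t$ is
\[
|I|_t=e^tL\lambda^{-1/2}|I| .
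\]
Let $\tau=\tau_\rho(I)\in[3,\infty]$ be the first time at which this beam meets $\cP$. We call $\ell_\rho(I)=\min(1,|I|_\tau)$ the \emph{level} of $I$.

Fix a real function $\vartheta\in C_c^\infty(-\frac12,\frac12)$ equal to $1$ on $[-\frac14,\frac14]$. For an interval $J\subset[-B,B]$ with center $X_J$, and for $\eta\in\R$, let
\[
\psi_{J,\eta}(X)=|J|^{-1/2}\vartheta\big((X-X_J)/|J|\big)e^{2i\eta X}.
\]
For $\psi=\psi_{J,\eta}$, we say that $n\in\kappa\mathbb Z_{\ge0}$ is \emph{allowed} if $|J|_n\le1$ and the beam over $J$ is free up to time $n+\kappa$. For allowed $n$ put
\[
k_n=(\lambda^{1/2}/L)^{1/2}e^{(-\frac12+i\lambda)t}\chi(t-n)\psi(X),\qquad F_n(\rho,\psi)=\lambda^{1/2}\la u_\rho,k_n\ra .
\]

The function $k_n$ is a $(|J|_n,K)$-packet with $\beta=t$, where $K$ depends on $\eta$ and $|J|$. We can remove this dependence when $|\eta|\le B$. Use instead the Busemann function $\beta=t+\log|1-\xi z|^2$ with $\xi=-\eta\lambda^{-1/2}/L$. Then $\lambda\beta=\lambda t+2\eta X+O(B^2/L^2)$, with the same bound on the derivatives of the remainder. So $k_n$ is also a $(|J|_n,K_0)$-packet, with $K_0$ depending only on $\chi$ and $\vartheta$.

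\begin{lemma}\label{lem:prop}
Uniformly for $|\eta|\le B$,
\[
\Big\|\sup_{n\ \mathrm{allowed}}|F_n-F_0|\Big\|_{L^2(\cE_0)}\le C_{B,J}L^{-2}+o(1).
\]
\end{lemma}

\begin{proof}
Let $\Theta_n$ be the compactly supported primitive of $\chi(t)-\chi(t-n)$, and put
\[
w=\omega\,\Theta_n(t)\psi(X),\qquad \omega=(\lambda^{1/2}/L)^{1/2}e^{(-\frac12+i\lambda)t}.
\]
Since $\Delta=-\partial_t^2-\partial_t-e^{-2t}\partial_x^2$, we have
\[
(\Delta-E)w=-2i\lambda(k_0-k_n)-\omega\,\Theta_n''\psi-\lambda L^{-2}e^{-2t}\omega\,\Theta_n\psi'' .
\]
Substitute this in the identity $\la u_\rho,(\Delta-E)w\ra=\la((\Delta-E)u)_\rho,w\ra$ and divide by $2\lambda$. Cut the three error terms into pieces supported in $|t-j|\le1$, using a fixed partition of unity. Here $0\le j\le C\log\lambda$. For each $j$, only $O(1/\kappa)$ different pieces occur as $n$ varies. Each is a multiple of a packet, to which we apply Lemma~\ref{lem:bessel} on the set of $\rho$ for which it occurs. The norm in question is therefore at most
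\[
C_{B,J}\sum_{0\le j\le C\log\lambda}\big(\lambda^{-1}+L^{-2}e^{-2j}+\lambda^{-1}\|(\Delta-E)u\|\big).
\]
The claim follows from \eqref{eq:standing}.
\end{proof}

\begin{prop}\label{prop:gaps}
There are positive functions $\nu(\delta)$ and $\delta'(\epsilon)$ with the following property. Fix $\delta,\epsilon\in(0,1)$, $B$ and $I\subset[-B,B]$, and let $L$ be sufficiently large. Let $\cE$ be the set of $\rho\in\cE_0$ such that $\ell_\rho(I)\ge\delta$ or $\ell_\rho(I)<\delta'(\epsilon)$. Then to each $\rho\in\cE$ we can assign an interval $J(\rho)\subset I$ with $|J(\rho)|\ge\nu(\delta)|I|$, so that
\[
\limsup_{\lambda\to\infty}\int_\cE|F_0(\rho,\psi_{J(\rho),\eta})|^2d\rho\le\epsilon\qquad\text{for all }|\eta|\le B .
\]
The intervals $J(\rho)$ are taken from a finite list, whose size and whose ratios $|J|/|I|$ depend only on $\delta$.
\end{prop}

\begin{proof}
\emph{Case 1: $\ell_\rho(I)\ge\delta$.} At the time when its width is $\delta/2$, the beam over $I$ is still free. Apply (D1) to it, with the open set $U'$. Divide $I$ into sufficiently many equal parts, their number depending only on $\delta$. We find one part $J$ and an allowed $n$ such that $|J|_n\ge c(\delta)$, and such that over $\supp k_n$ the tangent vectors of the beam lie in a fixed compact subset of $U$. For each $\lambda$, only boundedly many pairs $(J,n)$ occur.

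The images on $M$ of these packets $k_n$ are Lagrangian states whose amplitudes are bounded in $C^\infty$, uniformly in $\rho$ and $\lambda$. Let $A'$ be a compactly supported parametrix for $A$ near the compact set above. Then $(\mathrm{Id}-A'A)^*$ maps these states to $O(\lambda^{-\infty})$. So, up to $O(\lambda^{-\infty})$, we may replace $u$ by $A'Au$ in $F_n$. By Lemma~\ref{lem:bessel} and \eqref{eq:standing}, $F_n\to0$ in $L^2$. By Lemma~\ref{lem:prop}, this case contributes $O(L^{-4})$ in the limit.

\emph{Case 2: $\ell_\rho(I)<\delta$ and $\ell_\rho(I)<\delta'$.} Let $m$ be an integer to be chosen, and put $\delta'=\min(d(m+3),e^{-m-3})$. Divide $I$ into $N_0=\lceil4/\nu_0\rceil$ equal parts, and apply (D2) at time $\tau-1$. One of the parts $J$ has its concentric triple $3J$ contained in $I$, with the beam over $3J$ free up to time $\tau+m+2$.

Fix $J$, and let $\cE_J$ be the set of $\rho$ in this case for which $J$ is chosen. For integers $n$ let
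\[
\cE_{J,n}=\{\rho\in\cE_J:\ \tau+1\le n\le\tau+m+1\}.
\]
Then $n$ is allowed on $\cE_{J,n}$, and each $\rho\in\cE_J$ lies in at least $m$ of these sets. Let $T_n$ be the operator associated to $k_n$ and $\cE_{J,n}$, and put $\alpha_n=|J|_n$. We have $\|T_n\|\le C_{K_0}$.

We claim that if $e^{n'-n}>100N_0$, then $T_n$ and $T_{n'}$ satisfy the hypothesis of Lemma~\ref{lem:bessel}, with $\beta=\beta'=t$ and
\[
\theta_0=e^{-2m-4}\alpha_{n'}/20 .
\]
Suppose not. Then there are $\rho\in\cE_{J,n}$ and $\rho'\in\cE_{J,n'}$ such that a geodesic $\gamma$ of the first beam over $J$ crosses a geodesic $\gamma'$ of the second, at times within $\kappa$ of $n$ and $n'$ respectively, and at an angle less than $\theta_0$. Follow both backwards until $\gamma$ reaches its time $\tau=\tau_\rho(I)$. This takes a time $\sigma\le m+2$. At that moment the beam over $I$ meets $\cP$, so the distance from $\gamma$ to $\cP$ is at most
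\[
|I|_\tau\le eN_0\alpha_ne^{-\sigma}.
\]
On the other hand, the beam of $\rho'$ over $3J$ is free. So after going back a time $\sigma'\le\sigma$, the geodesic $\gamma'$ is at the center of a developed disc of radius $\alpha_{n'}e^{-\sigma'}/10$. The two geodesics stay within $\theta_0e^{\sigma}\le\alpha_{n'}e^{-\sigma}/20$ of each other. Hence $\gamma$ ends at distance at least $\alpha_{n'}e^{-\sigma}/20$ from $\cP$. This contradicts $\alpha_{n'}>100N_0\alpha_n$, and proves the claim.

Since $\lambda\alpha_n\alpha_{n'}=e^{n+n'}L^2|J|^2$, Lemma~\ref{lem:bessel} gives
\[
\|T_nT_{n'}^*\|\le C_{m,B,J}\,L^{-4}e^{-n-n'}\qquad\text{if }e^{|n'-n|}>100N_0 .
\]
The remaining entries of the operator matrix $(T_nT_{n'}^*)$ lie in a band of bounded width. Hence, for large $L$, we have $\sum_n\|T_nu\|^2\le C_1$, where $C_1$ depends only on $K_0$ and $N_0$. By Lemma~\ref{lem:prop},
\[
\limsup_{\lambda\to\infty}\int_{\cE_J}|F_0|^2d\rho\le\frac{2C_1}m+O(L^{-4}).
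\]
Sum over the $N_0$ choices of $J$, and take $m>4C_1N_0/\epsilon$. This fixes $\delta'(\epsilon)$ independently of $I$, $B$ and $\delta$. The proposition follows for large $L$.
\end{proof}

The same holds for $\bar u$, with $-U$ in place of $U$. We take $\nu$ and $\delta'$ small enough to work for both.

\subsection{Conclusion}
We first relate the two time directions. Let $s_*=\log L$. For $\rho\in\supp b$ put
\[
\rho^+=\Phi_{3+2s_*}(\rho),\qquad\rho^-=-\Phi_3(\rho).
\]
For large $\lambda$ both lie in $\cE_0$, and the maps $\rho\mapsto\rho^\pm$ are injective and preserve measure. Let $F^+(\rho,\psi)$ be $F_0(\rho^+,\psi)$. Let $F^-(\rho,\psi)$ be the complex conjugate of $F_0(\rho^-,\bar\psi)$, computed for $\bar u$. Proposition~\ref{prop:gaps} applies to both.

Write the two packets in the Fermi coordinates of $\rho$, and put $\sigma=s-3-s_*$. We find that $F^\pm(\rho,\psi)$ is a unimodular multiple of $C_\rho(a_\psi^\pm)$, up to $o(1)$ in $L^2(b\,d\rho)$, where
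\[
a^\pm_\psi=\chi(\pm\sigma-s_*)\,\Psi^\pm_\sigma(Y),\qquad\Psi_\sigma^\pm(Y)=e^{\pm iY^2/2}e^{\mp\sigma/2}\psi(\pm e^{\mp\sigma}Y).
\]
By Mehler's formula, the kernel of $e^{-i\sigma H}$ is
\[
(2\pi i\sinh\sigma)^{-1/2}\exp\Big(i\,\frac{(Y^2+Y'^2)\cosh\sigma-2YY'}{2\sinh\sigma}\Big).
\]
It follows that as $\sigma\to\pm\infty$, the functions $e^{i\sigma H}\Psi^\pm_\sigma$ converge in $L^2$ to a constant unimodular multiple of
\[
W_\pm\psi(Y)=\pi^{-1/2}\int e^{\mp i(X^2+Y^2/2)+2iXY}\psi(X)\,dX .
\]
The operators $W_\pm$ are unitary, and a Gaussian integral shows that $W_-^*W_+$ is a unimodular multiple of $\cF$. Put $\Pi_L=W_+^*e^{-i(3+s_*)H}\Pi$, $\psi^\flat_+=\psi$ and $\psi^\flat_-=\cF^*\psi$, so that $\la v^\pm,\psi\ra=\la v,\psi^\flat_\pm\ra$. After multiplying $a^\pm_\psi$ by unimodular constants, we have
\begin{equation}\label{eq:link}
\Pi_La_\psi^\pm\to\psi^\flat_\pm\quad\text{in }L^2\text{ as }L\to\infty,
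\end{equation}
uniformly for $\psi$ in compact sets.

We now choose the constants. Let $\delta_1=1/2$. For $i=1,\dots,100$ define successively
\[
\Gamma_i=\Gamma(\nu(\delta_i)/2),\qquad\epsilon_i=\min\Big(\frac12,\frac{c_*}{10\Gamma_i}\Big),\qquad\delta_{i+1}=\min\Big(\delta'(\epsilon_i),\frac{\delta_i}2\Big).
\]
Fix an integer $N\ge\max\Gamma_i$. We will take $B$ to be a large multiple of $2^N$, and then $L$ large. In the rest of the proof, the constants in $O(\cdot)$ are independent of $B$ and $L$.

Let $\one_B$ be the indicator function of $[-B,B]$, and put $P_B=\one_B\cF^*\one_B\cF$. A direct calculation gives
\begin{equation}\label{eq:box}
\|P_B\|_\HS^2=4B^2/\pi,\qquad(1-\one_B)P_B=0,\qquad\|(1-\one_B)\cF P_B\|_\HS^2=O(\log B).
\end{equation}
Since $\Pi_L$ has dense range, we can approximate $P_B$ arbitrarily well in Hilbert--Schmidt norm by a finite sum $P=\sum_k\la\cdot,\Pi_La_k\ra e_k$, with $e_k\in L^2(\R)$. Define
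\[
v_\rho=\sum_kC_\rho(a_k)\,e_k\in L^2(\R).
\]
By Lemma~\ref{lem:schur}, for every bounded operator $S$, every $\varphi\in L^2(\R)$ and every amplitude $a$,
\begin{align}
\int\|Sv_\rho\|^2\,b\,d\rho&\to c_*\|SP\|_\HS^2,\label{eq:v1}\\
\int|\la v_\rho,\varphi\ra-C_\rho(a)|^2\,b\,d\rho&\to c_*\|P^*\varphi-\Pi_La\|^2.\label{eq:v2}
\end{align}
Put $m_B=4c_*B^2/\pi$. By \eqref{eq:box} and \eqref{eq:v1}, if $P$ is close to $P_B$ then the limit of $\int\|v_\rho\|^2b\,d\rho$ is $m_B+O(1)$.

We apply Lemma~\ref{lem:up} to each $v_\rho$. Given $i$, call a dyadic interval $I$ \emph{good} for the sign $\pm$ if it lies in $[-B,B]$ and $\ell_{\rho^\pm}(I)\notin[\delta_{i+1},\delta_i)$. Its gap $I'$ is the middle half of the interval $J$ given by Proposition~\ref{prop:gaps} with $\delta=\delta_i$ and $\epsilon=\epsilon_i$.

The $100$ ranges $[\delta_{i+1},\delta_i)$ are disjoint, and there are two signs. So for some $i$, which we may take independent of $\lambda$, \eqref{eq:box} and \eqref{eq:v1} give
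\begin{equation}\label{eq:bad}
\limsup_{\lambda\to\infty}\int\Bad(v_\rho)\,b\,d\rho\le\frac{m_B}{50}+O(\log B).
\end{equation}

To estimate the gaps, note that by Plancherel's theorem
\[
\int_{I'}|v^\pm|^2\le\frac{|I|}\pi\int_\R|\la v^\pm,\psi_{J,\eta}\ra|^2d\eta .
\]
For $|\eta|\le B$ and $\psi=\psi_{J,\eta}$, we use
\[
|\la v_\rho^\pm,\psi\ra|^2\le2|C_\rho(a_\psi^\pm)|^2+2|\la v_\rho,\psi^\flat_\pm\ra-C_\rho(a^\pm_\psi)|^2 .
\]
By Proposition~\ref{prop:gaps}, the integral of the first term over the $\rho$ for which $I$ is good is at most $2\epsilon_i$ in the limit. It is bounded uniformly in $\eta$ by Lemma~\ref{lem:bessel}, so we may integrate in $\eta$. Summing over the $2B/|I|$ intervals of a given length and over both signs, these terms contribute at most $4\epsilon_i\cdot4B^2/\pi$.

For the second term, and for the range $|\eta|>B$, we sum over all possible $J$ and use \eqref{eq:v2} and \eqref{eq:v1}. By \eqref{eq:link}, if $L$ is large and $P$ is close to $P_B$, the contribution of each $J$ is bounded by a constant times
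\[
1+\int_{|\eta|\le B}\|(P_B^*-1)(\psi_{J,\eta})^\flat_\pm\|^2d\eta+\int_{|\eta|>B}\|P_B^*(\psi_{J,\eta})^\flat_\pm\|^2d\eta .
\]
Recall that $J\subset[-B,B]$, and that $|\cF\psi_{J,\eta}|$ is the translate by $\eta$ of a rapidly decreasing function depending only on $|J|$. For either sign, the first integrand is at most the mass of this translate outside $[-B,B]$, and the second is at most its mass inside. So both integrals are $O(1)$. There are $O(B)$ intervals $J$ in all, and hence
\begin{equation}\label{eq:gap}
\limsup_{\lambda\to\infty}\int\Gap(v_\rho)\,b\,d\rho\le\frac{4\epsilon_i}{c_*}\,m_B+O(B).
\end{equation}

Integrate the inequality of Lemma~\ref{lem:up} against $b\,d\rho$, and use \eqref{eq:bad} and \eqref{eq:gap}. We obtain
\[
m_B\le\tfrac15m_B+\tfrac25m_B+O(B).
\]
This is false for large $B$, and Theorem~\ref{thm:main} is proved. \qed

\section{The geodesic flow on hyperbolic cone surfaces}\label{sec:flow}

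We now verify (D1) and (D2). Put $d_0=r_1/4$. Consider a path that starts at a cone point $p$, has interior in $M$, and has length less than $r_1$. Its distance from $p$ equals the distance of its development from the developed initial point. So if it ends at a cone point, the two developed endpoints coincide. This has the following consequence.
\begin{itemize}
\item[($*$)] If a beam is free before time $t$ and then has width less than $d_0$, at most one of its geodesics meets $\cP$ during $[t,t+d_0]$.
\end{itemize}
The same holds for a thin family of rays issuing from a cone point. In particular there are only finitely many saddle connections of bounded length.

\begin{lemma}
Property {\rm(D2)} holds.
\end{lemma}

\begin{proof}
Develop the arc as $\{x\in I,\ t=0\}$, where $|I|=d$ is small depending on $m$. We may assume that the beam is cut by time $m$. Let $z_1=x_1+ie^{-t_1}$ be the first cut. By symmetry, assume that the longer part of $I\setminus\{x_1\}$ is the right one, $(x_1,x_*)$. Inductively let $z_{j+1}=x_{j+1}+ie^{-t_{j+1}}$ be the first cut of the beam over $(x_j,x_*)$. Stop at $z_k$ when there is no further cut by time $m$.

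By ($*$), $t_{j+1}\ge t_j+d_0$. So the geodesic segment from $z_j$ to $z_{j+1}$ is nearly vertical and lies in the free part of the beam. It is therefore a saddle connection of length at most $m+1$. For $1<j<k$, the sector at $z_j$ to the right of the two adjacent segments is part of the development, and its angle is $\pi+O(e^md)$. Saddle connections of length at most $m+1$ form only finitely many angles in $(0,2\pi)$. Thus, for small $d$, the angle is exactly $\pi$.

So $z_1,\dots,z_k$ lie on one geodesic of $\HH$. If $k\ge2$, this geodesic is a semicircle with some center $c$, and
\[
x_j-x_1=\frac{e^{-2t_1}-e^{-2t_j}}{x_1+x_j-2c}\qquad(j\ge2).
\]
The denominators are positive and increasing. Hence $x_k-x_1\le C_0(x_2-x_1)$, where $C_0=(1-e^{-2d_0})^{-1}$.

The beam over $(x_k,x_*)$ is free up to time $m$. If $k\ge2$, so is the beam over $(x_1,x_2)$. Indeed, by the same argument applied to the left sector at $z_2$, its first cut would lie on the semicircle beyond $z_2$, and hence to the right of $x_2$. One of these two intervals has length at least $d/(4C_0)$. We take its middle half.
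\end{proof}

Property (D1) rests on ergodicity of the flow, which is stated in \cite[Section 5]{BGH}. Stable and unstable manifolds are cut by the cone points, so Hopf's argument needs an extra step, as in Sinai's theory of billiards (see \cite{LW}). We include a proof.

In a small flow box, label geodesics by the forward and backward endpoints $(x,\xi)$ of their developments. Let $\Sigma^+$ be the set of those that meet $\cP$ in the future, and $\Sigma^-$ the set of those that meet it in the past. Each is a countable union of arcs. Along an arc the geodesics pass through a fixed developed cone point, so the arc is the graph of a M\"obius map and is nowhere horizontal or vertical. The set $\Sigma^+\cap\Sigma^-$ consists of saddle connections, and so is countable.

Let $m^+$ be the measure given by $|dx|$ on $\Sigma^+$, and $m^-$ the measure given by $|d\xi|$ on $\Sigma^-$. \emph{These measures are finite.} To see this, parametrize $\Sigma^+$ by the direction $\theta$ of arrival at the cone point and the time $t$ needed to get there. Then $|dx|\le Ce^{-t}|d\theta|$. For each $\theta$, the times $t$ at which the reversed ray crosses the box are uniformly separated, so the total mass is finite. The same argument applies to $m^-$.

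If a vertical segment $\{x\}\times[\xi,\xi']$ misses $\Sigma^+$, the development extends to the whole region swept out by its geodesics in the future. These geodesics are therefore forward asymptotic in $S^*M$. The analogous statement holds for horizontal segments, $\Sigma^-$, and the past.

\begin{lemma}\label{lem:ergodic}
The geodesic flow is defined almost everywhere and is ergodic.
\end{lemma}

\begin{proof}
The first claim holds because $\Sigma^\pm$ have measure zero. Let $f\in C_c(S^*M)$. Its forward and backward Birkhoff averages agree almost everywhere, and define a function $F(x,\xi)$ in each flow box. Almost every vertical line meets $\Sigma^+$ in finitely many points, and $F$ is constant between them. Hence $\partial_\xi F$ is a measure with $|\partial_\xi F|\le2\|f\|_\infty m^+$. Similarly $|\partial_xF|\le2\|f\|_\infty m^-$. So $F$ has bounded variation.

The restriction of the gradient of such a function to a smooth arc is the jump of its traces, times the unit normal, times arc length \cite[Theorem 3.77]{AFP}. On an arc of $\Sigma^+$ the measure $\partial_xF$ vanishes, because $m^-(\Sigma^+)=0$. Both components of the normal are nonzero. So the jump vanishes almost everywhere on the arc, and $\partial_\xi F$ vanishes there too. Thus $\partial_\xi F=0$, and likewise $\partial_xF=0$. Since $S^*M$ is connected, the Birkhoff average is constant almost everywhere.
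\end{proof}

\begin{lemma}
Property {\rm(D1)} holds.
\end{lemma}

\begin{proof}
We first show that every unstable arc contains a vector whose forward orbit enters $U$ without meeting $\cP$. In a flow box, a small piece of the arc is a horizontal segment $I\times\{\xi_0\}$. This segment has $m^+$ measure zero. So for some $\epsilon>0$, the rectangle $I\times[\xi_0,\xi_0+\epsilon]$ has $m^+$ measure less than $|I|/2$. For a set of $x\in I$ of positive measure, the vertical side of the rectangle over $x$ then misses $\Sigma^+$. By Lemma~\ref{lem:ergodic}, one of these vertical segments contains a geodesic that visits a given nonempty open set $U''\Subset U$ at arbitrarily large times. The geodesic $(x,\xi_0)$ is forward asymptotic to it, and so enters $U$.

Near a cone point, the distance to that point along an unstable arc is the distance to a point of $\HH$ along a horocycle. So every arc of length $\delta$ has a subarc of length $c(\delta)$ that stays at distance $c(\delta)$ from $\cP$. These subarcs form a compact family. The property in the previous paragraph persists, with the same time, for nearby vectors and nearby arcs. Compactness now gives $\nu$ and $T$. Decreasing $\nu$, we may assume that the image has length at most $1/2$.
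\end{proof}

\section{Hyperbolic polygons and the Schr\"odinger equation}\label{sec:polygons}

Let $M$ be a cone surface and $\Omega\subset M$ a nonempty open set. Apply Theorem~\ref{thm:main} with $A$ equal to multiplication by a cutoff supported in $\Omega$. For $\lambda\ge\lambda_0$ we get
\begin{equation}\label{eq:res}
\|u\|\le C\|u\|_{L^2(\Omega)}+C\frac{\log\lambda}\lambda\|(\Delta-\lambda^2)u\| .
\end{equation}

The double of a compact hyperbolic polygon is a cone surface whose cone angles are twice the interior angles. Odd and even reflection identify the Dirichlet and Neumann form domains with the odd and even parts of $H^1$ of the double. The latter is the form domain of the Friedrichs extension, since points have zero capacity. So the Dirichlet and Neumann Laplacians are the odd and even parts of $\Delta$, and \eqref{eq:res} holds on polygons too.

\begin{proof}[Proof of Theorem~\ref{thm:mass}]
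For eigenvalues at least $\lambda_0^2$, the bound is \eqref{eq:res}. The remaining eigenspaces are finite in number and finite dimensional. Their elements are real analytic on the connected regular part, so no nonzero one vanishes on $\Omega$.
\end{proof}

\begin{cor}\label{cor:schrodinger}
Let $M$ and $\Omega$ be as in Theorem~\ref{thm:mass}, and let $T>0$. There is $C$ such that for all $f\in L^2(M)$,
\[
\|f\|^2\le C\int_0^T\|e^{it\Delta}f\|_{L^2(\Omega)}^2\,dt .
\]
\end{cor}

\begin{proof}
We use the resolvent criterion \cite[Proposition 6.6.4]{TW}, which goes back to \cite{BZ}. Suppose that $\Delta$ has compact resolvent, that no eigenfunction vanishes on $\Omega$, and that
\[
\|u\|^2\le C\|u\|_{L^2(\Omega)}^2+\epsilon^2\|(\Delta-\omega)u\|^2
\]
for all real $\omega$ with $|\omega|$ large. The criterion states that the observability inequality then holds for every $T>\pi\epsilon$. For any $\epsilon>0$, the displayed estimate follows from \eqref{eq:res} when $\omega$ is large and positive, and from $\Delta\ge0$ when $\omega$ is large and negative.
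\end{proof}

By the usual duality, the Schr\"odinger equation on $M$ is exactly controllable from $\Omega$ in any positive time.

\end{document}
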